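\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mn}{\medskip\noindent}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\eps}{\varepsilon}

\title{Smooth Approximate Identities with Compact Support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study diffeomorphisms whose iterates return arbitrarily close to the
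identity together with all their derivatives. By Newman's theorem, a
non-trivial periodic homeomorphism of a connected manifold cannot fix an
open set pointwise. Ginzburg and G\"urel asked whether this remains true
for approximate identities, in particular in the $C^1$ topology. We show
that it fails in the $C^\infty$ topology in every dimension $n\geq3$,
even for volume-preserving flows supported in a ball. The restriction on
the dimension is sharp. We then prove that every closed connected
manifold of dimension at least three carries a weakly mixing
volume-preserving diffeomorphism with a sequence of iterates converging
to the identity in $C^\infty$. The manifold need not admit a circle
action.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is concerned with diffeomorphisms which are periodic up to an
arbitrarily small error. We ask whether such a map must move points in
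every open set, as a periodic map does. Let $M$ be a smooth manifold of
dimension $n$, without boundary, and let $0\leq\ell\leq\infty$. Following
Ginzburg and G\"urel \cite{GG}, a smooth compactly supported
diffeomorphism $f$ of $M$ is called a \emph{$C^\ell$-approximate
identity} if
\begin{equation}\label{eq:ai}
 f^{N_i}\longrightarrow\id\quad\text{in the $C^\ell$ topology}
\end{equation}
for some sequence of integers $N_i\to\infty$. Such maps are also called
rigid or recurrent. The basic examples are periodic maps and elements of
torus actions. The method of Anosov and Katok \cite{AK,FK} gives many
others, including weakly mixing ones, but it starts from a non-trivial
circle action on $M$.

\mn
For periodic maps there is a classical unique continuation principle.
Newman's theorem \cite{Newman}, \cite[Chapter III, Theorem 9.5]{Bredon}
states that a homeomorphism of finite order of a connected manifold which
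fixes a nonempty open set pointwise is the identity. The first part of
\cite[Question 2.3]{GG} asks whether approximate identities obey the same
principle:
\begin{quote}
If $M$ is connected and $f\neq\id$ is an approximate identity, does the
fixed point set of $f$ have empty interior?
\end{quote}
A positive answer would mean that $\R^n$ has no non-trivial approximate
identity. Ginzburg and G\"urel point out that the question is open
already for $C^1$-approximate identities of $\R^n$, $n\geq3$.

\mn
The answer is positive in several situations. Kolev and P\'erou\`eme
\cite[Theorem 1.1]{KP} proved that an orientation-preserving
homeomorphism $f\neq\id$ of the two-sphere satisfying \eqref{eq:ai} with
$\ell=0$ has exactly two fixed points. In any dimension, the answer is
positive if the iterates of $f$ are precompact in the $C^1$ topology. If
they are only equicontinuous, the question reduces to the Hilbert--Smith
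conjecture \cite[Section 2]{GG}, a proof of which was recently announced
in \cite{HS}. Finally, a symplectically aspherical manifold has no
non-trivial Hamiltonian $C^1$-approximate identity
\cite{PolGrowth}, \cite[Section 3]{GG}. See Alizadeh and Shelukhin
\cite{AS} for recent results of this kind in weaker metrics.

\mn
Our first theorem gives a negative answer in every dimension $n\geq3$,
for the strongest of the topologies in \eqref{eq:ai}. Throughout the
paper, we fix
\begin{itemize}
\item a manifold $M$ of dimension $n\geq3$ with a smooth positive density
$\mu$;
\item a nonempty, connected, relatively compact open set $U\subset M$;
\item an infinite set $\mathcal N$ of positive integers.
\end{itemize}
The flow of a vector field $X$ is denoted by $\phi_X^t$.

\begin{theorem}\label{thm:flow}
There exist a smooth divergence-free vector field $X$ on $M$, vanishing
outside $U$, and a sequence $N_i\to\infty$ in $\mathcal N$ such that
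$\phi_X^1\neq\id$ and
\begin{equation}\label{eq:flow}
 \phi_X^{N_i}\longrightarrow\id\quad\text{in the $C^\infty$ topology}.
\end{equation}
\end{theorem}

\mn
Here is the idea of the proof. Inside $U$ we find a copy of $\T^2\times
B$, where $\T=\R/\Z$ and $B$ is an open cube of dimension $n-2$, with
coordinates $(x,y,b)$. We start from a twist
\begin{equation}\label{eq:twist-intro}
 X=\omega(b)\,\partial_x,\qquad \omega\in C_c^\infty(B),\qquad
 \int_B\omega=0.
\end{equation}
Its flow is far from recurrent, since its derivative grows linearly. We
add a very slow drift in the variables $(y,b)$. The drift follows closed
curves which wind once around the $y$-circle and oscillate in $b$. We
choose these curves to be invariant under the rotation $y\mapsto y+1/q$,
and so that $\omega$, after a small correction, has mean zero on each of
them. When the drift has completed a fraction $1/q$ of a turn, the motion
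in $x$ has cancelled exactly and $b$ has returned to its initial value.
At that time the flow is \emph{equal} to
\begin{equation}\label{eq:return-intro}
 (x,y,b)\longmapsto\bigl(x,\,y+\beta(b)/q,\,b\bigr),
\end{equation}
where $\beta$ is a cut-off function chosen before $q$. This map is as
close to the identity as we wish. The perturbed field is itself conjugate
to a twist in the $y$ direction. The argument can therefore be repeated
with the two circles exchanged, and Baire's theorem concludes the proof.

\mn
The use of conjugacies commuting with a rational rotation comes from
Anosov and Katok \cite{AK}, and the Baire argument in a closure of
conjugates from Fathi and Herman \cite{FH}. Averaging a function along a
loop of diffeomorphisms appears in \cite{FH} and in Polterovich
\cite{PolLoops}. A slow rotation of a circle factor is used by Berger,
Gourmelon and Helfter \cite{BGH} to accumulate a prescribed map from
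small perturbations. The new point is Proposition~\ref{prop:closing},
which closes up a twist with compact support and so removes the need for
a global circle action.

\mn
Theorem~\ref{thm:flow} has the following consequences. For a
diffeomorphism $f$ of a closed Riemannian manifold, set
$\Gamma_N(f)=\max\bigl(\|Df^N\|_\infty,\|Df^{-N}\|_\infty\bigr)$.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item[(i)] The space $\R^n$ admits a $C^\infty$-approximate identity
$f\neq\id$ if and only if $n\geq3$.
\item[(ii)] Let $M$ be closed and connected, $n\geq3$, and $x_0\in M$.
The identity component of the group of $\mu$-preserving diffeomorphisms
fixing $x_0$ contains an element $f$ of infinite order which generates a
non-discrete subgroup for the $C^\infty$ topology. In particular,
\begin{equation}\label{eq:growth}
 \liminf_{N\to\infty}\Gamma_N(f)=1.
\end{equation}
\end{enumerate}
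\end{corollary}

\mn
Polterovich \cite[1.4.G(iv)]{PolGrowth} asked whether, for some manifold
of dimension at least three, the group in (ii) admits a lower bound for
$\Gamma_N$ tending to infinity. By \eqref{eq:growth}, there is no such
bound even if it is allowed to depend on the element.

\mn
Our second theorem shows that the dynamics inside $U$ can be made weakly
mixing. This cannot be improved to mixing, which is incompatible with
\eqref{eq:ai}.

\begin{theorem}\label{thm:mixing}
There exist a smooth $\mu$-preserving diffeomorphism $f$ of $M$, equal to
the identity outside $U$, and a sequence $N_i\to\infty$ in $\mathcal N$
such that $f$ is weakly mixing on $(U,\mu)$ and
\begin{equation}\label{eq:mixing}
 f^{N_i}\longrightarrow\id\quad\text{in the $C^\infty$ topology}.
\end{equation}
\end{theorem}

\mn
One may take $U=M$ when $M$ is closed and connected. Thus weakly mixing
$C^\infty$-approximate identities exist on all such manifolds of
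dimension at least three, including those with no non-trivial circle
action, such as closed hyperbolic manifolds. For the proof, we arrange
that the twist produced by Proposition~\ref{prop:closing} is a rational
rotation on a set of almost full measure. A conjugation of Anosov--Katok
type then equidistributes its circles, and a small shear destroys the
remaining correlations.

\mn
Question 2.3 of \cite{GG} also asks whether an \emph{isolated} fixed
point of an approximate identity can be degenerate. We leave that part
open.

\mn
Section~\ref{sec:flows} establishes the closing property of twists and
derives Theorem~\ref{thm:flow} and Corollary~\ref{cor:main}.
Section~\ref{sec:mixing} contains the proof of
Theorem~\ref{thm:mixing}. Two elementary constructions are postponed to
Appendix~\ref{app}.

\section{Compactly supported flows}\label{sec:flows}

\subsection{Twists}

We normalize $\mu$ so that $\mu(U)=1$, and we set
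\begin{equation}\label{eq:W}
 I=(0,1),\qquad B'=(0,1)^{n-3},\qquad B=I\times B',\qquad W=\T^2\times B.
\end{equation}
Points of $W$ are written $(x,y,b)$, with $b=(r,z)\in I\times B'$. For
$n=3$, the factor $B'$ is a point and the variable $z$ is absent. By
Lemma~\ref{lem:coordinates}, we may identify $W$ with an open subset of
$U$ of full measure, in such a way that $\mu=dx\,dy\,db$ on $W$.

\mn
Let $\mathcal G$ be the group of smooth, compactly supported,
volume-preserving diffeomorphisms of $W$. Elements of $\mathcal G$ are
extended to $M$ by the identity, and compactly supported vector fields on
$W$ are extended by zero. The $C^m$ norms below refer to the coordinates
$(x,y,b)$. For objects supported in a fixed compact subset of $W$,
convergence in all these norms is equivalent to $C^\infty$ convergence on
$M$.

\mn
We use a discrete form of the condition $\int\omega=0$ in
\eqref{eq:twist-intro}.

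\begin{definition}\label{def:twist}
A function $a\in C_c^\infty(I)$, extended by zero to $\R$, is
\emph{balanced} if there are an open interval $J$ with $\supp a\subset
J\Subset I$ and an integer $k\geq2$ such that
\begin{equation}\label{eq:balanced}
 \sum_{j\in\Z}a(r+jh)=0,\qquad r\in\R,\qquad h=|J|/k.
\end{equation}
A \emph{profile} is a function $\omega(b)=a(r)\chi(z)$ with $a$ balanced
and $\chi\in C_c^\infty(B')$. For $n=3$ we take $\chi=1$. A \emph{twist}
is a vector field of the form $\omega(b)\partial_x$ or
$\omega(b)\partial_y$, where $\omega$ is a profile.
\end{definition}

\mn
Twists are divergence-free and compactly supported in $W$, and a constant
multiple of a profile is a profile. Although a profile has mean zero, it
can equal $1$ on any given compact set.

\begin{lemma}\label{lem:plateau}
For every compact set $C\subset B$, there are profiles $\beta$ and
$\widetilde\beta$ such that $\beta(b)=1$ and $\widetilde\beta(b)=r$ on
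$C$, and every linear combination of $\beta$ and $\widetilde\beta$ is a
profile.
\end{lemma}

\begin{proof}
Choose open intervals $J_0\Subset J_1\Subset J\Subset I$ with $C\subset
J_0\times B'$. Take $k\geq2$ so large that $h=|J|/k$ is smaller than the
distances from $J_0$ to $\partial J_1$ and from $J_1$ to $\partial J$.
For $g\in C_c^\infty(J_1)$, the function
\[
 a_g(r)=g(r+h)-g(r)
\]
is supported in $J$ and satisfies \eqref{eq:balanced}, because the sum
telescopes. If $g(r)=r/h$ on $J_0+[0,h]$, then $a_g=1$ on $J_0$. If
$g(r)=r(r-h)/(2h)$ there, then $a_g(r)=r$ on $J_0$. Multiply these two
functions by the same $\chi\in C_c^\infty(B')$, equal to $1$ on the
projection of $C$.
\end{proof}

\subsection{Averaging a balanced function}

For an open rectangle $R\subset\R^2$, let $\Ham(R)$ be the group of
time-one maps of time-dependent Hamiltonians with compact support in $R$.
We work in the strip $(0,1)\times\R$, with coordinates $(s,r)$ and
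projection $\pi(s,r)=r$. Given a balanced function $a$ and a Borel map
$G$ of the strip into itself, set
\begin{equation}\label{eq:AG}
 A_G(r)=\int_0^1a\bigl(\pi G(s,r)\bigr)\,ds.
\end{equation}
This is the mean of $a$ along the image of a horizontal segment. The next
lemma makes all these means small in $C^m$. It is essential that the
column $0<s\leq1/k$, which is left untouched, does not depend on the
required accuracy.

\begin{lemma}\label{lem:averaging}
Let $a$ be balanced, with $J$ and $k$ as in Definition~\ref{def:twist}.
There is an open interval $J^*$, with $J\subset J^*\Subset I$, which has
the following property. For all $m\in\N$ and $\eps>0$, there exists
$H\in\Ham\bigl((1/k,1)\times J^*\bigr)$ such that
\begin{equation}\label{eq:averaging}
 \|A_H\|_{C^m}<\eps.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\delta>0$ so that $J^*=J+[-\delta,\delta]\Subset I$ and $\supp
a\subset J+c$ for $|c|\leq\delta$. For a map $G$ of the strip, write
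\[
 G^c=\sigma_c\circ G\circ\sigma_c^{-1},\qquad \sigma_c(s,r)=(s,r+c).
\]

\mn
\textit{Step 1: A discontinuous model.}
Let $\tau_j:J\to J$ be the translation by $jh$ modulo $|J|$. Divide
$(0,1)\times J$ into $k-1$ columns of equal width. Define
$\Phi(s,r)=(s,\tau_j(r))$ on the $j$-th column, $1\leq j\leq k-1$, and
$\Phi=\id$ elsewhere.

Let $|c|\leq\delta$. For almost every $r\in J+c$, the point $r$ and the
$k-1$ points $\tau_j(r-c)+c$ are exactly the points of $r+h\Z$ lying in
$J+c$. This interval contains $\supp a$, so the values of $a$ at these
$k$ points add up to zero by \eqref{eq:balanced}. Hence
\begin{equation}\label{eq:model}
 A_{\Phi^c}=-\frac{a}{k-1}\qquad\text{almost everywhere},
\end{equation}
both sides being zero outside $J+c$.

The map $\tau_j$ exchanges two adjacent intervals $J'$ and $J''$ whose
union is $J$. It is obtained by reversing $J'$ and $J''$ separately and
then reversing $J$. Therefore, on each column and up to a null set,
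$\Phi$ is a product of three half-turns of rectangles about their
centres; the two reversals of $s$ cancel. All these maps preserve area.
By Lemma~\ref{lem:half-turn}, for every $\eta>0$ there is thus a map
$G\in\Ham\bigl((0,1)\times J\bigr)$ which agrees with $\Phi$ outside a
set of area less than $\eta$.

\mn
\textit{Step 2: Smoothing by conjugation.}
Fix $\nu\in C_c^\infty(-\delta,\delta)$ with $\nu\geq0$ and $\int\nu=1$.
Set $\overline A_G=\int\nu(c)A_{G^c}\,dc$. The substitution $r'=r-c$
gives
\begin{equation}\label{eq:smoothing}
 \overline A_G(r)=\int_0^1\!\!\int_\R\nu(r-r')\,
 a\bigl(\pi G(s,r')+r-r'\bigr)\,dr'\,ds.
\end{equation}
In this formula, derivatives with respect to $r$ fall only on $\nu$ and
$a$. It follows that $\overline A_\Phi$ is smooth, so it equals
$-a/(k-1)$ everywhere by \eqref{eq:model}. It also follows that
\[
 \|\overline A_G-\overline A_\Phi\|_{C^m}\leq C_m\eta
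\]
whenever $G=\Phi$ outside a set of area $\eta$, where $C_m$ depends only
on $m$, $\nu$ and $a$. By Step~1, we may fix
$G\in\Ham\bigl((0,1)\times J\bigr)$ such that
\begin{equation}\label{eq:mean-close}
 \Bigl\|\overline A_G+\frac{a}{k-1}\Bigr\|_{C^m}<\eps.
\end{equation}

\mn
\textit{Step 3: Juxtaposition.}
Since $G$ is smooth, the map $c\mapsto A_{G^c}$ is continuous from
$[-\delta,\delta]$ to $C^m$. We approximate $\overline A_G$ by Riemann
sums. By \eqref{eq:mean-close}, there are finitely many
$c_i\in[-\delta,\delta]$ and $\lambda_i>0$, with $\sum\lambda_i=1$, such
that
\begin{equation}\label{eq:riemann}
 \Bigl\|\sum_i\lambda_iA_{G^{c_i}}+\frac{a}{k-1}\Bigr\|_{C^m}<\eps.
\end{equation}
Divide $(1/k,1)$ into intervals of lengths $(1-1/k)\lambda_i$. Over the
$i$-th interval, let $H$ be the conjugate of $G^{c_i}$ by the increasing
affine change of the variable $s$. Let $H=\id$ for $s\leq1/k$. An affine
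map has constant Jacobian, so $H\in\Ham\bigl((1/k,1)\times J^*\bigr)$.
Moreover,
\[
 A_H=\frac ak+\Bigl(1-\frac1k\Bigr)\sum_i\lambda_iA_{G^{c_i}}
 =\Bigl(1-\frac1k\Bigr)
 \Bigl(\frac{a}{k-1}+\sum_i\lambda_iA_{G^{c_i}}\Bigr),
\]
and \eqref{eq:averaging} follows from \eqref{eq:riemann}.
\end{proof}

\subsection{Closing up a twist}

The following proposition is the main step of the paper. It also holds,
by symmetry, with $x$ and $y$ exchanged.

\begin{proposition}\label{prop:closing}
Let $X=\omega(b)\partial_x$ be a twist. There is a compact set $C\subset
B$ with the following property. Let $\beta$ be a profile equal to $1$ on
$C$, and let $m\in\N$ and $\eps>0$. Then there are positive integers $q$
and $N_0$ such that, for every integer $N\geq N_0$, there exists
$K\in\mathcal G$ for which the vector field
\begin{equation}\label{eq:Xprime}
 X'=K_*\Bigl(\frac{\beta(b)}{qN}\,\partial_y\Bigr)
\end{equation}
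is supported in $\T^2\times\supp\beta$ and satisfies
\begin{equation}\label{eq:closing}
 \|X'-X\|_{C^m}<\eps,\qquad \|\phi_{X'}^N-\id\|_{C^m}<\eps.
\end{equation}
\end{proposition}

\begin{proof}
Write $\omega(b)=a(r)\chi(z)$, and let $k$ and $J^*$ be as in
Lemma~\ref{lem:averaging}. Choose $\chi_1\in C_c^\infty(B';[0,1])$ equal
to $1$ on $\supp\chi$, and set
\[
 C=\overline{J^*}\times\supp\chi_1 .
\]
Fix also $\lambda\in C^\infty(\T)$, supported in $(0,1/k)$, with
$\int\lambda=1$. Let $\beta$, $m$ and $\eps$ be given. We shall choose
$q$, then a map $H$, and then $N_0$, in this order.

\mn
\textit{Step 1: Choice of $q$ and $H$.}
Take $q$ so large that the map
\begin{equation}\label{eq:S}
 S(x,y,b)=\bigl(x,\,y+\beta(b)/q,\,b\bigr)
\end{equation}
satisfies $\|S-\id\|_{C^m}<\eps$. By Lemma~\ref{lem:averaging}, there is
$H\in\Ham\bigl((1/k,1)\times J^*\bigr)$ such that the function
\begin{equation}\label{eq:e}
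 e(y,b)=-\lambda(qy)\,\chi(z)\,A_H(r)
\end{equation}
satisfies
\begin{equation}\label{eq:e-small}
 \|e\|_{C^m}<\eps/2.
\end{equation}
Since $A_H$ vanishes outside $J^*$, the function $e$ is supported in
$\T\times C$.

\mn
\textit{Step 2: A cohomological equation.}
Let $(H^\tau)_{0\leq\tau\leq1}$ be a Hamiltonian isotopy from $\id$ to
$H$, with compact support in $(1/k,1)\times J^*$. We place $q$ rescaled
copies of it around the $y$-circle. Namely, for $y=(j+s)/q$ with
$j\in\Z$ and $0\leq s<1$, define
\begin{equation}\label{eq:Hhat}
 \widehat H(y,r,z)=\Bigl(\frac{j+s'}{q},\,r',\,z\Bigr),
 \qquad (s',r')=H^{\chi_1(z)}(s,r).
\end{equation}
This is a smooth diffeomorphism of $\T\times B$, supported in $\T\times
C$. It preserves area on each slice $z=\text{const}$, hence it preserves
volume. It commutes with the rotation $y\mapsto y+1/q$.

We regard $\omega$ as a function on $\T\times B$. Since $\chi_1=1$ on
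$\supp\chi$, we have
\begin{equation}\label{eq:mean-omega}
 q\int_0^{1/q}\omega\bigl(\widehat H(y,b)\bigr)\,dy=\chi(z)A_H(r).
\end{equation}
The map $\widehat H$ fixes every point with $0\leq s\leq1/k$, and $e$
vanishes at all other points. Hence $e\circ\widehat H=e$. By \eqref{eq:e}
and \eqref{eq:mean-omega}, the function
\[
 w=(\omega+e)\circ\widehat H
\]
is $1/q$-periodic in $y$ and has mean zero over a period, for every $b$.
Consequently,
\begin{equation}\label{eq:u}
 u(y,b)=\int_0^yw(y',b)\,dy'
\end{equation}
is a smooth function on $\T\times B$ which is $1/q$-periodic in $y$. Both
$w$ and $u$ are supported in $\T\times C$.

\mn
\textit{Step 3: The new vector field.}
For a positive integer $N$, set $\kappa=1/(qN)$ and
\begin{equation}\label{eq:K}
 K(x,y,b)=\bigl(x+\kappa^{-1}u(y,b),\ \widehat H(y,b)\bigr).
\end{equation}
Then $K\in\mathcal G$, and $K$ is supported in $\T^2\times C$. Put
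$Y=\kappa\beta\,\partial_y$. Since $\partial_yu=w$ and $\beta w=w$,
\[
 DK(x,y,b)\,Y=w(y,b)\,\partial_x
 +\kappa\,D\widehat H(y,b)\bigl(\beta(b)\partial_y\bigr).
\]
The coefficient $w(y,b)$ is the value of $\omega+e$ at $\widehat H(y,b)$.
We obtain
\begin{equation}\label{eq:pushforward}
 X'=K_*Y=X+e\,\partial_x+\frac1{qN}\,\widehat H_*(\beta\,\partial_y).
\end{equation}
This field is supported in $\T^2\times\supp\beta$. Neither $e$ nor
$\widehat H$ depends on $N$. So \eqref{eq:e-small} gives
$\|X'-X\|_{C^m}<\eps$ for all $N$ larger than some $N_0$.

\mn
\textit{Step 4: The time-$N$ map.}
By the choice of $\kappa$, we have $\phi_Y^N=S$. The set $\T^2\times C$
and its complement are invariant under both $S$ and $K$. On the
complement, $K$ is the identity. On $\T^2\times C$, the map $S$ is the
rotation $y\mapsto y+1/q$, which commutes with $K$ by Step~2. Thus $S$
and $K$ commute everywhere, and
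\begin{equation}\label{eq:exact-return}
 \phi_{X'}^N=K\circ S\circ K^{-1}=S.
\end{equation}
The second inequality in \eqref{eq:closing} now follows from Step~1.
\end{proof}

\begin{remark}
The derivatives of $K$ become large with $N$, and we have no control on
$\phi_{X'}^t$ for $0<t<N$. The conjugacy disappears from
\eqref{eq:exact-return} only because it commutes exactly with $S$. This
is why the means in \eqref{eq:mean-omega} have to be corrected to zero,
and why it is not enough to make them small.
\end{remark}

\subsection{From the closing property to recurrence}

Let $\mathcal X$ be the Fr\'echet space of smooth divergence-free vector
fields on $M$ which vanish outside $U$. Let $\mathcal D$ be the group of
smooth $\mu$-preserving diffeomorphisms of $M$ which are the identity
outside $U$. With the $C^\infty$ topology, $\mathcal D$ is a completely
metrizable topological group; we fix a compatible metric $d$. For each
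$t$, the map $X\mapsto\phi_X^t$ is continuous from $\mathcal X$ to
$\mathcal D$. Set
\begin{equation}\label{eq:T}
 \mathcal T=\{K_*X;\ K\in\mathcal G,\ X\text{ a twist}\}\subset\mathcal X.
\end{equation}

\begin{lemma}\label{lem:dense}
For every $X\in\mathcal T$, there are sequences $X_i\in\mathcal T$ and
$N_i\in\mathcal N$ such that
\[
 N_i\to\infty,\qquad X_i\to X\ \text{ in }\mathcal X,\qquad
 \phi_{X_i}^{N_i}\to\id\ \text{ in }\mathcal D.
\]
\end{lemma}

\begin{proof}
Suppose first that $X$ is a twist. Take $C$ from
Proposition~\ref{prop:closing} and $\beta$ from Lemma~\ref{lem:plateau}.
Apply the proposition with $m=i$, $\eps=1/i$ and an integer
$N_i\in\mathcal N$ larger than $N_0$ and $i$. The resulting fields $X_i$
belong to $\mathcal T$ and are supported in the fixed compact set
$\T^2\times\supp\beta$. So the convergence holds on $M$. For the field
$K_*X$, with $K\in\mathcal G$ fixed, use the sequence $K_*X_i$ and the
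continuity of conjugation by $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
The closure $\overline{\mathcal T}$ of $\mathcal T$ in $\mathcal X$ is a
Baire space. For $j\geq1$, set
\begin{equation}\label{eq:Oj}
 \mathcal O_j=\bigl\{X\in\overline{\mathcal T};\ d(\phi_X^N,\id)<1/j
 \ \text{ for some }N\in\mathcal N,\ N\geq j\bigr\}.
\end{equation}
This set is open in $\overline{\mathcal T}$, and it is dense by
Lemma~\ref{lem:dense}. Hence $\bigcap_j\mathcal O_j$ is dense. The
condition $\phi_X^1\neq\id$ defines an open subset of
$\overline{\mathcal T}$, which contains every non-zero twist. Any $X$
lying in this subset and in $\bigcap_j\mathcal O_j$ has the required
properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For $n\geq3$, assertion (i) is Theorem~\ref{thm:flow} with $U$ a ball.
For $n=2$, a compactly supported approximate identity extends to an
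orientation-preserving recurrent homeomorphism of the sphere with
infinitely many fixed points. It is the identity by
\cite[Theorem 1.1]{KP}. For $n=1$, the map is increasing, so every orbit
is monotone and a recurrent point is fixed.

For (ii), let $U$ be a small ball with $x_0\notin\overline U$, and let
$f=\phi_X^1$ be given by Theorem~\ref{thm:flow}. The flow of $X$ fixes
$x_0$, so $f$ lies in the required identity component. The map $f\neq\id$
fixes an open set pointwise, hence it has infinite order by Newman's
theorem. Since $f^{\pm N_i}\to\id$ in $C^\infty$, the group generated by
$f$ is not discrete and $\Gamma_{N_i}(f)\to1$. Finally, $\Gamma_N(f)\geq1$
for every $N$.
\end{proof}

\section{Weakly mixing approximate identities}\label{sec:mixing}

\subsection{Equidistribution of circles}

Let $B_0\Subset B$ be an open box and $P=\T^2\times B_0$. For a function
$\psi$ on $P$, we denote by $\psi_P$ its mean over $P$, and we set
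\begin{equation}\label{eq:E}
 E\psi(x,b)=\int_\T\psi(x,y,b)\,dy.
\end{equation}
The next lemma is a version of the usual Anosov--Katok step
\cite{AK,FH}. We prove it here because we need compact support in $P$.

\begin{lemma}\label{lem:equi}
Let $\psi$ be continuous on $\overline P$, let $D$ be a positive integer,
and let $\eps>0$. There is $\Lambda\in\mathcal G$, supported in $P$ and
commuting with the rotation $y\mapsto y+1/D$, such that
\begin{equation}\label{eq:equi}
 \|E(\psi\circ\Lambda)-\psi_P\|_{L^2(P)}<\eps.
\end{equation}
\end{lemma}

\begin{proof}
Write points of $P$ as $(y,v)$, with $v=(x,b)\in Z=\T\times B_0$. Let
$\mathcal K$ be the group generated by the flows of the compactly
supported divergence-free vector fields on $Z$. Since $\dim Z\geq2$, each
coordinate field agrees near any given point with such a vector field. A
$\mathcal K$-invariant function in $L^2(Z)$ therefore has zero gradient
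in the sense of distributions, and is constant.

Consider the closed convex hull in $L^2(Z)$ of the functions
$(E\psi)\circ\gamma$, $\gamma\in\mathcal K$. Its unique element of least
norm is $\mathcal K$-invariant, hence constant. This constant is
$\psi_P$, because $\mathcal K$ preserves the mean. So some finite convex
combination $\sum\lambda_i(E\psi)\circ\gamma_i$ is within $\eps/2$ of
$\psi_P$. Each $\gamma_i$ is joined to the identity by a smooth compactly
supported path in $\mathcal K$. We can thus form a smooth compactly
supported loop $(\gamma_s)_{s\in\T}$ in $\mathcal K$ which rests at each
$\gamma_i$ for a time arbitrarily close to $\lambda_i$. For a suitable
such loop,
\begin{equation}\label{eq:loop}
 \Bigl\|\int_\T(E\psi)\circ\gamma_s\,ds-\psi_P\Bigr\|_{L^2(Z)}<\eps.
\end{equation}

For a positive multiple $Q$ of $D$, define
$\Lambda(y,v)=(y,\gamma_{Qy}(v))$. This map belongs to $\mathcal G$, is
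supported in $P$, and commutes with $y\mapsto y+1/D$. As $Q\to\infty$,
the uniform continuity of $\psi$ gives
\[
 E(\psi\circ\Lambda)(v)=\int_\T\psi\bigl(y,\gamma_{Qy}(v)\bigr)\,dy
 \longrightarrow\int_\T\!\int_\T\psi\bigl(y,\gamma_s(v)\bigr)\,dy\,ds,
\]
uniformly in $v$. The limit is the integral in \eqref{eq:loop}, so
\eqref{eq:equi} holds for large $Q$.
\end{proof}

\subsection{From equidistribution to weak mixing}

Let $\mathcal F$ be the closure in $\mathcal D$ of the set
$\{\phi_X^1;\ X\in\mathcal T\}$. It is a nonempty Baire space, invariant
under conjugation by $\mathcal G$. Scalar products are taken in
$L^2(U,\mu)=L^2(W)$.

\begin{lemma}\label{lem:correlation}
Let $\xi\in C_c^\infty(W;\mathbb C)$ have mean zero, and let $\delta>0$.
The set
\begin{equation}\label{eq:Wset}
 \mathcal W(\xi,\delta)=\bigl\{f\in\mathcal F;\
 |\langle\xi\circ f^t,\xi\rangle|<\delta\ \text{ for some }t\in\N\bigr\}
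\end{equation}
is open and dense in $\mathcal F$.
\end{lemma}

\begin{proof}
The set is open because each correlation depends continuously on $f$. For
density, it suffices to approximate the maps $K\phi_X^1K^{-1}$, where
$K\in\mathcal G$ and $X$ is a twist. Replacing $\xi$ by $\xi\circ K$, we
may suppose that $K=\id$. By symmetry and scaling, we may also suppose
that $X=\omega\partial_x$ and $|\xi|\leq1$. Let $\mathcal V$ be an open
neighbourhood of $\phi_X^1$ in $\mathcal F$. Choose $0<\eps<1/2$ with
$\eps+9\eps^2<\delta$, and an open box $B_0\Subset B$ such that
$P=\T^2\times B_0$ has measure at least $1-\eps$.

\mn
\textit{Step 1: Reduction to a rational rotation on $P$.}
Let $C$ be given by Proposition~\ref{prop:closing}. Apply
Lemma~\ref{lem:plateau} to $C\cup\overline{B_0}$ to obtain $\beta$ and
$\widetilde\beta$. For an integer $D\geq1$ and $\eta\in\R$, write
\[
 T_\eta(x,y,b)=\bigl(x,\ y+\beta(b)/D+\eta\widetilde\beta(b),\ b\bigr).
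\]
This is the time-one map of a twist. By Proposition~\ref{prop:closing},
we can choose $D=qN$ and $K_1\in\mathcal G$ so that
$K_1T_0K_1^{-1}\in\mathcal V$. On $P$, the map $T_0$ is the rotation
$y\mapsto y+1/D$.

\mn
\textit{Step 2: A change of conjugacy.}
The function $\psi=\xi\circ K_1$ has mean zero on $W$ and is bounded by
$1$. Hence $|\int_P\psi|\leq\eps$ and $\|\psi_P\|_{L^2(P)}\leq2\eps$. Let
$\Lambda$ be given by Lemma~\ref{lem:equi}, and set $K_2=K_1\Lambda$ and
$\zeta=\xi\circ K_2$. Then
\begin{equation}\label{eq:Ezeta}
 \|E\zeta\|_{L^2(P)}\leq3\eps.
\end{equation}
The map $\Lambda$ commutes with $T_0$, since it commutes with it on the
invariant set $P$ and is the identity elsewhere. So
$K_2T_0K_2^{-1}=K_1T_0K_1^{-1}\in\mathcal V$. We fix $\eta\neq0$ so small
that
\[
 f=K_2T_\eta K_2^{-1}\in\mathcal V.
\]

\mn
\textit{Step 3: Decay of the correlation.}
We have $\langle\xi\circ f^t,\xi\rangle=\langle\zeta\circ
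T_\eta^t,\zeta\rangle$. The contribution of $W\setminus P$ is at most
$\eps$ in absolute value. On $P$, the map $T_\eta^t$ adds $t/D+t\eta r$
to $y$. Expanding $\zeta=\sum_{l\in\Z}\zeta_l(x,b)e^{2\pi ily}$, we find
that the contribution of $P$ equals
\begin{equation}\label{eq:fourier}
 \sum_{l\in\Z}e^{2\pi ilt/D}\int_{\T\times B_0}
 |\zeta_l(x,b)|^2\,e^{2\pi ilt\eta r}\,dx\,db.
\end{equation}
By the Riemann--Lebesgue lemma, each term with $l\neq0$ tends to zero as
$t\to\infty$. The series is dominated by the convergent series
$\sum_l\|\zeta_l\|_{L^2}^2$. So \eqref{eq:fourier} tends to
$\|\zeta_0\|_{L^2}^2=\|E\zeta\|_{L^2(P)}^2$, and \eqref{eq:Ezeta} gives
\[
 \limsup_{t\to\infty}|\langle\xi\circ f^t,\xi\rangle|
 \leq\eps+9\eps^2<\delta.
\]
Thus $f\in\mathcal V\cap\mathcal W(\xi,\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
By Lemma~\ref{lem:dense}, each of the open sets
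\[
 \mathcal R_j=\bigl\{f\in\mathcal F;\ d(f^N,\id)<1/j
 \ \text{ for some }N\in\mathcal N,\ N\geq j\bigr\}
\]
is dense in $\mathcal F$. Let $(\xi_p)$ be a sequence of mean-zero
functions in $C_c^\infty(W;\mathbb C)$ which is dense in the space
$L^2_0$ of mean-zero functions of $L^2(U,\mu)$. By
Lemma~\ref{lem:correlation} and Baire's theorem, there exists
\[
 f\in\bigcap_j\mathcal R_j\ \cap\ \bigcap_{p,j}\mathcal W(\xi_p,1/j).
\]
This map satisfies \eqref{eq:mixing}. Suppose that it is not weakly
mixing on $U$. Then there are a unit vector $\Psi\in L^2_0$ and a complex
number $c$, $|c|=1$, with $\Psi\circ f=c\Psi$. Choose $p$ with
$\|\xi_p-\Psi\|_{L^2}<1/4$. For every $t$,
\[
 |\langle\xi_p\circ f^t,\xi_p\rangle|
 \geq|\langle\Psi\circ f^t,\Psi\rangle|-\frac14-\frac14\cdot\frac54
 =\frac7{16}.
\]
This contradicts $f\in\mathcal W(\xi_p,1/3)$.
\end{proof}

\appendix
\section{Two auxiliary constructions}\label{app}

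The first construction uses the following case of a theorem of Greene and
Shiohama \cite{GS}. If two volume forms on a connected oriented
non-compact manifold without boundary define the same orientation and
have the same finite total volume, then one is the pull-back of the other
by a diffeomorphism.

\begin{lemma}\label{lem:coordinates}
Assume that $\mu(U)=1$. There is a diffeomorphism $\iota$ from $W$ onto
an open subset of $U$ of full measure such that $\iota^*\mu=dx\,dy\,db$.
\end{lemma}

\begin{proof}
Give $U$ a complete Riemannian metric. The complement of the cut locus of
a point is an open set of full measure, diffeomorphic to
$\R^n=\R^3\times\R^{n-3}$. Remove from $\R^3$ the vertical axis and a
horizontal circle centred on it. What remains is the product of a circle
and a punctured open half-plane, which is diffeomorphic to
$\T^2\times\R$. Hence $U$ contains an open set of full measure
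diffeomorphic to $W$. The pull-back of $\mu$ to $W$ and $dx\,dy\,db$ both
have total volume $1$, and the theorem of Greene and Shiohama applies.
\end{proof}

\begin{lemma}\label{lem:half-turn}
Let $R\subset\R^2$ be an open rectangle and let $\eta>0$. There is an
element of $\Ham(R)$ which agrees with the half-turn of $R$ about its
centre outside a set of area less than $\eta$.
\end{lemma}

\begin{proof}
Place the centre of $R$ at the origin. Choose a smooth convex domain
$\Omega\Subset R$, symmetric about the origin, such that
$R\setminus\Omega$ has area less than $\eta/2$. Let $F$ be the square of
the norm whose unit ball is $\Omega$. This function is even, homogeneous
of degree two, and smooth without critical points away from the origin.
Its Hamiltonian flow commutes with dilations, so all orbits in
$\R^2\setminus\{0\}$ have the same least period $T$. The map $-\id$
commutes with the flow and acts on each orbit as an involution without
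fixed points. It is therefore the time-$T/2$ map.

For small $\rho>0$, choose $\theta\in C^\infty(\R)$ which is constant
near $0$, vanishes on $[1,\infty)$, and satisfies $\theta'=T/2$ on
$[\rho,1-\rho]$. The Hamiltonian $\theta(F)$ is smooth and compactly
supported in $R$. Its time-one map equals $-\id$ on the set
$\{\rho\leq F\leq1-\rho\}$, whose complement in $R$ has area less than
$\eta$ when $\rho$ is small.
\end{proof}

\end{document}
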